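\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\numberwithin{equation}{section}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{theorem}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\f}{\varphi}
\newcommand{\vep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}
\title[Hessian symmetrization without convexity]{Symmetrization for Hessian equations without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^n$ be an $(m-1)$-convex domain, where $2\leq m\leq n-1$. We prove a P\'olya--Szeg\H{o} principle, a comparison theorem of Talenti type and the Faber--Krahn inequality for the $m$-Hessian operator on $\Omega$, with no hypothesis on level sets. We also prove the Alexandrov--Fenchel inequalities for sublevel sets of entire $m$-convex functions. The main tool is a smooth approximation of $k$-convex envelopes by Berman's exponential penalization, carried out in one more dimension.
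\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $\Omega$ be a domain in $\R^n$, $n\geq 3$. By this we mean a non-empty bounded open set with smooth boundary, which may be disconnected. Denote by $\sigma_j$ the $j$-th elementary symmetric function and by $\Gamma_k$ the cone $\{\sigma_1>0,\dots,\sigma_k>0\}$. A function $u$ of class $\Cc^2$ is \emph{$m$-convex} if the eigenvalues of $D^2u$ lie in $\overline\Gamma_m$. The domain is \emph{$k$-convex} if the principal curvatures $\kappa$ of its boundary lie in $\overline\Gamma_k$, and \emph{strictly} so if they lie in $\Gamma_k$. For $0\leq j\leq n-2$ we set
$$
c_j:=\binom{n-1}{j}|\Sp^{n-1}|,\qquad V_j(\Omega):=\frac1{c_j}\int_{\partial\Omega}\sigma_j(\kappa),\qquad r_j(\Omega):=V_j(\Omega)^{\frac1{n-1-j}},
$$
and we let $r_{-1}(\Omega)$ be the radius of a ball having the same volume as $\Omega$. For a ball all the $r_j$ equal the radius.

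Let $\Phi_m(\Omega)$ be the set of $m$-convex functions in $\Cc^2(\overline\Omega)$ which are negative in $\Omega$ and vanish on $\partial\Omega$. If it is non-empty then $\Omega$ is $(m-1)$-convex, and it is non-empty when $\Omega$ is strictly $(m-1)$-convex \cite{CNS3}. The Hessian equation and its energy are
$$
\sigma_m(D^2u)=f,\qquad I_m[u]:=\int_\Omega(-u)\,\sigma_m(D^2u)\,dx .
$$
For $m=1$ sharp estimates for this equation come from Schwarz symmetrization \cite{Ta76}. Talenti \cite{Ta81}, for $m=n=2$, and Tso \cite{Ts89}, in general, found the right substitute: each sublevel set $\{u<t\}$ is replaced by the ball of radius $r_{m-2}(\{u<t\})$. When the sublevel sets are convex, this operation lowers the energy and leads to a pointwise comparison with a radial solution. The proof applies to each sublevel set the Alexandrov--Fenchel inequalities
\begin{equation}\label{eq: AF}
r_{-1}\leq r_0\leq r_1\leq\cdots\leq r_k ,
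\end{equation}
with $k=m-1$.

The sublevel sets of an $m$-convex function are in general only $(m-1)$-convex. Trudinger \cite{Tr97} developed the symmetrization theory for all $m$-convex functions on the basis of \cite{Tr94}, where \eqref{eq: AF} is stated for all $k$-convex domains. The argument of \cite{Tr94} is incomplete (see \cite{GL09}). Later work on the sharp estimates, and in particular on the Faber--Krahn inequality \cite{Ga09,DG14}, has therefore assumed that the level sets of the solution are convex. The problem is to remove this assumption when $2\leq m\leq n-1$.

Much is known about \eqref{eq: AF} itself. Guan and Li \cite{GL09} proved it for star-shaped $k$-convex domains. This was extended to spiral-star-shaped domains by J.~Li \cite{Li26}, and axisymmetric hypersurfaces are treated by Sheng and Wang \cite{SW26}. For $k=1$ Huisken proved it for outward minimizing domains, see \cite{HI01,FS14,AFM22}. Under the stronger hypothesis of $(k+1)$-convexity, Chang and Wang \cite{CW13} obtained it with non-sharp constants, and the sharp bound $r_{-1}\leq r_k$ is due to them for $k\leq2$ \cite{CW14} and to Qiu \cite{Qi15} in general. Very recently the case $n=3$ has been settled by Li and Li \cite{LL26a} and by Fogagnolo and Mazzieri \cite{FM26}; see also \cite{LL26b} for $k=n-2$. For general $n$ and $k$ these results do not apply to the sublevel sets of a $(k+1)$-convex function, not even when its domain is a ball.

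\medbreak

Our first result is a symmetrization theorem for arbitrary $m$-convex functions. For a radial Lipschitz function $g$ on a ball $B_R$, vanishing on the boundary, the energy is understood as $I_m[g]=\frac{c_{m-1}}m\int_0^Rr^{n-m}|g'|^{m+1}dr$. We call $\Omega$ \emph{globally $k$-convex} if $\Omega=\{v<0\}$ for a smooth $(k+1)$-convex function $v$ on $\R^n$ which has $0$ as a regular value. Convex domains and strictly $k$-convex star-shaped domains are of this type.

\begin{theorem}\label{theorem: symmetrization}
Let $2\leq m\leq n-1$ and $u\in\Phi_m(\Omega)$. Let $B$ be the ball of radius $r_{m-2}(\Omega)$ centered at the origin. There is a radially non-decreasing Lipschitz function $u^\sharp$ on $\overline B$, vanishing on $\partial B$, such that $\min u^\sharp=\min u$ and:
\begin{enumerate}[\rm(i)]
\item $|\{u^\sharp<t\}|\geq|\{u<t\}|$ for all $t\leq0$;
\item $I_m[u^\sharp]\leq I_m[u]$;
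\item $u^\sharp\geq w$, where $w$ is the radial $m$-convex solution of $\sigma_m(D^2w)=f^\star$ in $B$ with zero boundary values, and $f^\star$ is the decreasing Schwarz rearrangement of $f=\sigma_m(D^2u)$, extended by zero.
\end{enumerate}
If $\Omega$ is globally $(m-1)$-convex, $u^\sharp$ can be taken to be Tso's symmetrand: it equals $t$ on the sphere of radius $r_{m-2}(\{u<t\})$ for each regular value $t\in(\min u,0]$.
\end{theorem}

By (i) and (iii) we have $\|u\|_{L^q(\Omega)}\leq\|w\|_{L^q(B)}$ for all $0<q\leq\infty$. Taking $f$ constant gives the Saint-Venant inequality for the Hessian torsion problem. Next consider
$$
\lambda_m(\Omega):=\inf_{u\in\Phi_m(\Omega)}\frac{I_m[u]}{\int_\Omega|u|^{m+1}dx}.
$$
On a connected strictly $(m-1)$-convex domain this is the principal eigenvalue of $\sigma_m(D^2u)=\lambda|u|^m$, by a theorem of Wang \cite{Wa94}.

\begin{theorem}\label{theorem: FK}
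Let $2\leq m\leq n-1$ and let $\Omega$ be an $(m-1)$-convex domain. If $B$ is a ball with $V_{m-2}(B)=V_{m-2}(\Omega)$ then $\lambda_m(\Omega)\geq\lambda_m(B)$.
\end{theorem}

The same method gives new cases of \eqref{eq: AF}. Let $\sigma_k^+$ be the continuous function which equals $\sigma_k$ on $\Gamma_k$ and $0$ elsewhere. For a bounded set $E$ let $P^*(E)$ be the infimum of the perimeters of bounded sets containing $E$.

\begin{theorem}\label{theorem: AF}
Let $1\leq k\leq n-2$.
\begin{enumerate}[\rm(a)]
\item Every globally $k$-convex domain satisfies \eqref{eq: AF}.
\item Every domain $\Omega$ satisfies
$$
\frac1{c_k}\int_{\partial\Omega}\sigma_k^+(\kappa)\geq\left(\frac{P^*(\Omega)}{c_0}\right)^{\frac{n-1-k}{n-1}} .
$$
In particular $r_0\leq r_k$ for $k$-convex outward minimizing domains.
\end{enumerate}
\end{theorem}

For $k=1$ this is the circle of results of Huisken and of Agostiniani, Fogagnolo and Mazzieri \cite{AFM22}. We do not prove \eqref{eq: AF} for all $k$-convex domains, and Theorems \ref{theorem: symmetrization} and \ref{theorem: FK} do not need it.

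\medbreak

The central idea comes from complex pluripotential theory. Following Berman \cite{Be19}, Lu and Nguyen \cite{LN15} approximate the envelope of an obstacle by solutions of a complex Hessian equation containing a factor $e^{\beta(\f-h)}$, with $\beta\to+\infty$. This gives both a regularization and the orthogonal relation: the Hessian measure of the envelope lives on the contact set and is dominated there by that of the obstacle. As in \cite{BB10,LN15}, this relation determines the derivative of the energy of the envelope.

In Section \ref{sec: envelope} we apply the same penalization to the curvature equation for star-shaped hypersurfaces. The sublevel sets of $u$ are not star-shaped. However, rescaled copies of them can be stacked into a single long star-shaped domain of $\R^{n+1}$, and we take the envelope of this domain. Adding a dimension in this way is inspired by the elliptic regularization of Huisken and Ilmanen \cite{HI01}. In Section \ref{sec: thin} we show that long thin star-shaped domains satisfy, slice by slice, the inequalities \eqref{eq: AF} with the constants of $\R^n$ rather than those of $\R^{n+1}$. For this we localize the monotonicity formula of Guan and Li. Section \ref{sec: radius} combines the two steps, and the three theorems are deduced in Section \ref{sec: proofs}.

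\section{Preliminaries}
From now on $1\leq k\leq n-2$. We will often use the identity
\begin{equation}\label{eq: ck}
k\,c_k=(n-k)\,c_{k-1}.
\end{equation}

\subsection{Elementary symmetric functions}
For a symmetric $n\times n$ matrix $A$ we write $\sigma_j$ for $\sigma_j$ of its eigenvalues and $T_j=\partial\sigma_{j+1}/\partial A$ for its Newton tensors, with $\sigma_{-1}=0$ and $T_{-1}=0$. Then
$$
T_{j-1}A=\sigma_jI-T_j,\qquad \tr T_j=(n-j)\sigma_j,\qquad \tr(T_{j-1}A)=j\sigma_j .
$$
If $A\in\overline\Gamma_k$ then $0\leq T_j\leq(n-j)\sigma_jI$ for $j\leq k-1$. The cone $\Gamma_k$ is convex and stable under addition of non-negative matrices, and $\sigma_k$ and $\sigma_k/\sigma_{k-1}$ are increasing on it \cite{CNS3}. The tensors $T_j$ are divergence free when $A$ is the Hessian of a function or the second fundamental form of a hypersurface in Euclidean space \cite{Re73}.

Newton's inequality says that $\sigma_{k+1}\sigma_{k-1}\leq\sigma_k^2$, and with a constant smaller than $1$ which depends on the number of variables. We need a version which has the sharp constant for $n-1$ variables, at the cost of an error term attached to one direction.

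\begin{lem}\label{lem: Newton}
Let $\gamma=\frac{k(n-1-k)}{(k+1)(n-k)}$. There is a constant $\alpha=\alpha(n,k)$ such that for all $A\in\Gamma_k$ and all $Z\in\R^n$ with $|Z|\leq1$,
$$
\frac{\sigma_{k+1}\sigma_{k-1}}{\sigma_k}\leq\gamma\,\sigma_k+\alpha\big(\sigma_k-T_k(Z,Z)\big)+(1-|Z|^2)\,\sigma_k .
$$
\end{lem}
\begin{proof}
Set $n_j=\binom{n-1}j$, with $n_{-1}=0$. Then $\gamma=n_{k+1}n_{k-1}/n_k^2$. Put $\gamma'=n_kn_{k-2}/n_{k-1}^2$ and $\alpha=1-2\gamma+\gamma\gamma'$. We have $\gamma,\gamma'\in[0,1)$ and
$$
\gamma+\alpha=\gamma'+(1-\gamma)(1-\gamma')\geq\gamma' .
$$
Let $a$ be an eigenvalue of $A$ and let $q_j=n_jp_j$ be the elementary symmetric functions of the other $n-1$ eigenvalues, so that $\sigma_j=q_j+aq_{j-1}$. We claim that
\begin{equation}\label{eq: Newton eigen}
\sigma_{k+1}\sigma_{k-1}\leq\sigma_k\big((\gamma+\alpha)\sigma_k-\alpha q_k\big).
\end{equation}
The right-hand side minus the left-hand side equals
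$$
(\gamma q_k^2-q_{k+1}q_{k-1})+a(\gamma\gamma'q_kq_{k-1}-q_{k+1}q_{k-2})+a^2\big((\gamma+\alpha)q_{k-1}^2-q_kq_{k-2}\big).
$$
For $k=1$ this is non-negative by Newton's inequality. For $k\geq2$ it is at least
\begin{equation}\label{eq: quadratic}
n_{k+1}n_{k-1}\mathsf A+a\,n_{k+1}n_{k-2}\mathsf B+a^2n_kn_{k-2}\mathsf C,
\end{equation}
where $\mathsf A=p_k^2-p_{k+1}p_{k-1}$, $\mathsf B=p_kp_{k-1}-p_{k+1}p_{k-2}$ and $\mathsf C=p_{k-1}^2-p_kp_{k-2}$.

The binary cubic $p_{k-2}X^3+3p_{k-1}X^2Y+3p_kXY^2+p_{k+1}Y^3$ is, up to a constant, an iterated partial derivative of the real-rooted form $\sum_jq_jX^{n-1-j}Y^j$. By Rolle's theorem its derivative in any direction $(x,y)$ is a real-rooted quadratic form or is zero. The discriminant of this quadratic form is a positive multiple of $\mathsf Cx^2+\mathsf Bxy+\mathsf Ay^2$. Hence $\mathsf A,\mathsf C\geq0$ and $\mathsf B^2\leq4\mathsf A\mathsf C$, which is Rosset's inequality \cite{Ro89}. Since $n_{k+1}n_{k-2}\leq n_kn_{k-1}$, the polynomial \eqref{eq: quadratic} in $a$ is non-negative. This proves \eqref{eq: Newton eigen}.

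Now diagonalize $A$. The $i$-th eigenvalue of $T_k$ is the number $q_k$ associated with the $i$-th eigenvalue of $A$. Multiply \eqref{eq: Newton eigen} by $Z_i^2$, sum over $i$, and add $1-|Z|^2$ times the inequality $\sigma_{k+1}\sigma_{k-1}\leq\sigma_k^2$. Since $\gamma+\alpha\geq0$ the lemma follows.
\end{proof}

\subsection{Level sets}
Let $u$ be a smooth function. At a point where $\nabla u\neq0$ we denote by $\kappa$ the principal curvatures of the level set with respect to $\nabla u/|\nabla u|$. Then
\begin{equation}\label{eq: level}
T_j(D^2u)(\nabla u,\nabla u)=|\nabla u|^{j+2}\sigma_j(\kappa).
\end{equation}
In particular $\kappa\in\overline\Gamma_k$ if $u$ is $(k+1)$-convex.

\begin{defi}
A \emph{Morse defining function} of $\Omega$ is a function $u\in\Cc^\infty(\overline\Omega)$ which is negative in $\Omega$, vanishes on $\partial\Omega$, and has only non-degenerate critical points, none of them on $\partial\Omega$. We write $\Omega_t:=\{u<t\}$.
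\end{defi}

\begin{lem}\label{lem: variation}
If $u$ is a Morse defining function and $t\in(\min u,0]$ is a regular value then
$$
V_{k-1}(\Omega_t)=\frac{n-k}{c_k}\int_{\Omega_t}\sigma_k(\kappa)\,dx .
$$
\end{lem}
\begin{proof}
By \eqref{eq: level} the vector field $|\nabla u|^{-k}T_{k-1}(D^2u)\nabla u$ has normal component $\sigma_{k-1}(\kappa)$ on the level sets and divergence $k\sigma_k(\kappa)$. Near a critical point $x_0$ the field is $O(|x-x_0|^{1-k})$ and its divergence is $O(|x-x_0|^{-k})$. Since $k<n$ the divergence theorem applies, and we conclude by \eqref{eq: ck}.
\end{proof}

We fix a regularized maximum $M$. This is a smooth convex function on $\R^2$, non-decreasing in each variable, such that $\max\leq M\leq\max+1$ and $M(a,b)=\max(a,b)$ when $|a-b|\geq1$. If $u$ and $v$ are $m$-convex then so is $M(u,v)$.

\begin{lem}\label{lem: global}
Let $\Omega$ be globally $k$-convex and let $u\in\Cc^\infty(\overline\Omega)$ be $(k+1)$-convex. If $t$ is a regular value with $\min u<t<\min_{\partial\Omega}u$ then $\{u<t\}$ is globally $k$-convex.
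\end{lem}
\begin{proof}
Let $v$ be an entire $(k+1)$-convex function defining $\Omega$, and fix $C>\max(u-t)+1$. For $\Lambda$ large the function $M(u-t,\Lambda v+C)$ equals $u-t$ near $\{u\leq t\}$, is positive on the rest of $\Omega$, and equals $\Lambda v+C$ near $\partial\Omega$. We extend it by $\Lambda v+C$ outside $\Omega$.
\end{proof}

\begin{exa}
{\rm Let $\Omega=\{N<1\}$, where $N$ is positive, smooth and homogeneous of degree one on $\R^n\setminus\{0\}$. If $\Omega$ is strictly $k$-convex then $N^p$ is $(k+1)$-convex away from $0$ for $p$ large, by \eqref{eq: level}. If $\Omega$ is convex then $N$ is convex. Composing with a convex non-decreasing function which vanishes near $0$, we see that $\Omega$ is globally $k$-convex in both cases.

On $\R^{k+1}\times\R^{n-k-1}$ the function $|x'|^2+\vep(|x''|^2-1)^2$ is $(k+1)$-convex for small $\vep>0$. Its small sublevel sets are globally $k$-convex and have the homotopy type of $\Sp^{n-k-2}$.}
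\end{exa}

\subsection{Star-shaped hypersurfaces}
Points of $\R^{n+1}$ are written $X=(y,z)$ with $y\in\R^n$. A \emph{star-shaped domain} of $\R^{n+1}$ is a compact set
$$
D_\f:=\{r\theta:\ \theta\in\Sp^n,\ 0\leq r\leq e^{\f(\theta)}\},\qquad\f\in\Cc^\infty(\Sp^n).
$$
On its boundary we denote by $\nu$ the outer normal, by $A=\nabla\nu$ the second fundamental form and by $\omega=\langle X,\nu\rangle>0$ the support function. With $W=\sqrt{1+|\nabla\f|^2}$, the area element, the support function and the mean curvature are given by
\begin{equation}\label{eq: radial}
dS=e^{n\f}W\,d\theta,\qquad\omega=\frac{e^\f}W,\qquad e^\f\sigma_1=\frac nW-\dv\frac{\nabla\f}W .
\end{equation}
We use two existence theorems.

\begin{thm}[\cite{CNS4}]\label{thm: CNS}
Let $\Psi$ be a smooth positive function on $\{a\leq|X|\leq b\}\subset\R^{n+1}$, where $a<1<b$. Assume that $|X|^k\Psi$ is non-increasing along rays, is at least $\binom nk$ on $|X|=a$ and is at most $\binom nk$ on $|X|=b$. Then there is a strictly $k$-convex star-shaped domain whose boundary lies in this shell and satisfies $\sigma_k=\Psi(X)$.
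\end{thm}

\begin{thm}[\cite{Ge90,Ur90}]\label{thm: GU}
Let $D\subset\R^{n+1}$ be a strictly $k$-convex star-shaped domain. The flow with outward normal speed $\sigma_{k-1}/\sigma_k$ starting from $\partial D$ has a smooth solution for all $t\geq0$, which consists of boundaries of strictly $k$-convex star-shaped domains.
\end{thm}

\section{Approximation of the $k$-convex envelope}\label{sec: envelope}
In this section we enclose an arbitrary star-shaped domain in a strictly $k$-convex one, whose curvature measure is almost a part of the curvature measure of the obstacle. This is the counterpart of the approximation theorem and the orthogonal relation of \cite{LN15}.

\begin{thm}\label{thm: envelope}
Let $G=D_h$ be a star-shaped domain of $\R^{n+1}$ and let $\vep>0$. There exist a strictly $k$-convex star-shaped domain $D\supset G$ and a continuous function $\eta:\partial G\to(0,1)$ such that
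\begin{equation}\label{eq: envelope size}
\max_D|y|\leq2\max_G|y|,\qquad\max_D|X|\leq2\max_G|X|,
\end{equation}
and such that, for $p\in\{0,1\}$ and every bounded Lipschitz function $\chi$ on $\R^{n+1}$,
\begin{equation}\label{eq: orthogonal}
\left|\int_{\partial D}\chi\,\sigma_k\,\omega^p\,dS-\int_{\partial G}\chi\,\eta\,\sigma_k^+\,\omega^p\,dS\right|\leq\vep\,(\sup|\chi|+\Lip\chi).
\end{equation}
\end{thm}
\begin{proof}
Write $A_\f(\theta)$ for the second fundamental form of $\partial D_\f$ at $e^{\f(\theta)}\theta$. If $\f_1-\f_2$ attains its maximum at $\theta$, a dilate of $D_{\f_2}$ contains $D_{\f_1}$ and touches it in the direction $\theta$. Hence
\begin{equation}\label{eq: touch}
e^{\f_1}A_{\f_1}\geq e^{\f_2}A_{\f_2}\quad\text{at }\theta .
\end{equation}
The function $g_0=e^{kh}\sigma_k^+(A_h)$ is continuous and non-negative. Fix $\delta\in(0,1)$ and a smooth function $g$ with $g_0<g<g_0+\delta$. For $\beta>1$ consider the equation
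\begin{equation}\label{eq: beta}
e^{k\f}\sigma_k(A_\f)=g\,e^{\beta(h-\f)} .
\end{equation}
It corresponds to $\Psi(r\theta)=r^{-k-\beta}g(\theta)e^{\beta h(\theta)}$, so by Theorem \ref{thm: CNS} it has a smooth solution $\f$ with $D=D_\f$ strictly $k$-convex. We set $\eta=e^{\beta(h-\f)}$, and we show that $D$ and $\eta$ have the required properties when $\delta$ is small and then $\beta$ is large. Below, $C$ depends only on $G$, and $\beta$ is large in terms of $g$.

\medbreak\noindent{\bf Step 1}: Position of $D$. At a maximum point of $h-\f$, \eqref{eq: touch} shows that $A_h\in\Gamma_k$ and
$$
g>e^{kh}\sigma_k(A_h)\geq e^{k\f}\sigma_k(A_\f)=g\,e^{\beta(h-\f)} .
$$
Thus $\f>h$ everywhere, that is, $D\supset G$ and $\eta<1$.

At a point of $\partial D$ where $|y|$ is maximal, $D$ is touched from outside by a round cylinder, so $\sigma_k\geq\binom{n-1}k|y|^{-k}\geq e^{-k\f}$. At a point where $|X|$ is maximal it is touched by a sphere, and again $\sigma_k\geq e^{-k\f}$. At both points \eqref{eq: beta} gives $\f-h\leq\beta^{-1}\log\max g\leq\log2$. This proves \eqref{eq: envelope size}, and $|\f|\leq C$.

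\medbreak\noindent{\bf Step 2}: Gradient bound. Write the right-hand side of \eqref{eq: beta} as $e^{\beta(F-\f)}$, where $F=h+\beta^{-1}\log g$. If $\f_1,\f_2$ are strictly $k$-convex solutions with data $F_1,F_2$, then \eqref{eq: touch} gives $\max(\f_1-\f_2)\leq\max(F_1-F_2)$. We apply this to $\f\circ Q$ and $\f$, where $Q$ is a rotation. Any two points of $\Sp^n$ at distance $d$ are related by a rotation which moves every point by at most $d$. Therefore $\Lip\f\leq\Lip F\leq\Lip h+1$.

\medbreak\noindent{\bf Step 3}: Concentration on the contact set. Let $\mathbf a(\zeta)=\zeta/\sqrt{1+|\zeta|^2}$. Since $\sigma_1>0$ on $\partial D$, \eqref{eq: radial} gives $\dv\big(\mathbf a(\nabla\f)-\mathbf a(\nabla h)\big)\leq C$. Multiplying by $\eta\leq1$ and integrating by parts we get
$$
\beta\int_{\Sp^n}\eta\,\big\langle\nabla\f-\nabla h,\ \mathbf a(\nabla\f)-\mathbf a(\nabla h)\big\rangle\,d\theta\leq C .
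$$
The map $\mathbf a$ is uniformly monotone on bounded sets, so Step 2 yields $\int\eta|\nabla\f-\nabla h|^2\leq C/\beta$. We also have $0\leq\eta(\f-h)\leq1/\beta$.

By \eqref{eq: radial} and \eqref{eq: beta} the first integral in \eqref{eq: orthogonal} equals
$$
\int_{\Sp^n}\eta\,g\,\chi(e^\f\theta)\,e^{(n-k+p)\f}\,(1+|\nabla\f|^2)^{\frac{1-p}2}\,d\theta .
$$
The second one is the same expression with $g_0$ and $h$ in place of $g$ and $\f$, and with the same $\eta$. Their difference is thus at most $C(\delta+\beta^{-1/2})(\sup|\chi|+\Lip\chi)$.
\end{proof}

\section{Thin domains}\label{sec: thin}
We now study star-shaped domains of bounded width whose length tends to infinity.

\begin{defi}
Let $L_i\to+\infty$. A sequence $(D_i)$ of strictly $k$-convex star-shaped domains of $\R^{n+1}$ is \emph{$k$-thin} if there is a constant $R$ such that
$$
D_i\subset\{|y|\leq R,\ |z|\leq RL_i\}\qquad\text{and}\qquad\int_{\partial D_i}\sigma_k\,dS\leq RL_i .
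$$
We set $s=z/L_i$ and $D_i^s=\{y:(y,L_is)\in D_i\}$. For $0\leq j\leq k$ we define a positive measure $\mu_{j,i}$ on $\R$ by
$$
\mu_{j,i}(\chi):=\frac1{c_jL_i}\int_{\partial D_i}\chi(s)\,\sigma_j\,dS .
$$
\end{defi}

We often drop the index $i$. Integrals without a domain are taken over $\partial D_i$. The symbol $O(1)$ stands for a quantity bounded in terms of $n$, $R$ and the test function $\chi$.

\subsection{Integral formulas}
Let $\nu_z$ be the last component of $\nu$. Let $Z=\nabla z$ and $Y=\nabla(|y|^2/2)$ be tangential gradients, and write $\langle y,\nu\rangle$ for $\langle(y,0),\nu\rangle$. Then
$$
|Z|^2=1-\nu_z^2,\quad\nabla Z=-\nu_zA,\quad\nabla\nu_z=AZ,\quad\nabla Y=I-Z\otimes Z-\langle y,\nu\rangle A .
$$
For a smooth function $\chi=\chi(s)$ we integrate the divergences of $\chi\nu_zT_{j-1}Z$, of $\chi T_{j-1}Y$ and of $\chi zT_{j-1}Z$. This gives the following localized Minkowski formulas:
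\begin{align}
\int\chi\big(\sigma_j-T_j(Z,Z)\big)&=(j+1)\int\chi\sigma_j\nu_z^2-\frac1L\int\chi'\nu_zT_{j-1}(Z,Z),\label{eq: M1}\\
j\int\chi\sigma_j\langle y,\nu\rangle&=\int\chi\big((n+1-j)\sigma_{j-1}-T_{j-1}(Z,Z)\big)+\frac1L\int\chi'T_{j-1}(Z,Y),\label{eq: M2}\\
j\int\chi\sigma_j\,z\nu_z&=\int(\chi+s\chi')\,T_{j-1}(Z,Z).\label{eq: M3}
\end{align}

\begin{lem}\label{lem: thin bounds}
Let $(D_i)$ be $k$-thin and $\chi\in\Cc^\infty_c((0,+\infty))$. For $0\leq j\leq k$ we have $\int\sigma_j=O(L)$, so that the sequence is also $j$-thin if $j\geq1$, and
\begin{equation}\label{eq: E1}
\int|\chi|\,\sigma_j\nu_z^2=O(1),\qquad\int\chi\big(\sigma_j-T_j(Z,Z)\big)=O(1).
\end{equation}
Moreover
\begin{align}
k\int\chi\sigma_k\langle y,\nu\rangle&=(n-k)\int\chi\sigma_{k-1}+O(1),\label{eq: E2}\\
k\int\chi\sigma_k\,\omega&=\int\big((n+1-k)\chi+s\chi'\big)\sigma_{k-1}+O(1).\label{eq: E3}
\end{align}
\end{lem}
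\begin{proof}
Let $1\leq j\leq k$, and take $\chi=1$ in the three formulas. By \eqref{eq: M1} we have $\int T_{j-1}(Z,Z)\leq\int\sigma_{j-1}$. Then \eqref{eq: M2} gives $(n-j)\int\sigma_{j-1}\leq jR\int\sigma_j$. Hence $\int\sigma_j=O(L)$ for $0\leq j\leq k$.

Adding \eqref{eq: M2} and \eqref{eq: M3} we get $j\int\sigma_j\omega=(n+1-j)\int\sigma_{j-1}=O(L)$. Also $\int\omega=(n+1)|D_i|=O(L)$. Since $\omega>0$ we have $L|s\nu_z|=|\omega-\langle y,\nu\rangle|\leq\omega+R$. It follows that $\int\sigma_j|s\nu_z|=O(1)$ for $0\leq j\leq k$.

This gives the first estimate in \eqref{eq: E1}, because $s$ is bounded below on the support of $\chi$. The second one follows from \eqref{eq: M1} and $0\leq T_{j-1}\leq n\sigma_{j-1}I$. Inserting it into \eqref{eq: M2} and \eqref{eq: M3} we obtain \eqref{eq: E2} and \eqref{eq: E3}.
\end{proof}

After passing to a subsequence we may therefore assume that each $\mu_{j,i}$ converges weakly to a measure $\mu_j$. We define $\varrho_j\geq0$ by requiring that $\varrho_j^{\,n-1-j}$ be the density of the absolutely continuous part of $\mu_j$. By the coarea formula and Fatou's lemma,
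\begin{equation}\label{eq: slices}
c_0\,\varrho_0(s)^{n-1}\geq\liminf_{i\to\infty}P^*(D_i^s)\quad\text{for almost every }s .
\end{equation}

\subsection{The inverse curvature flow}
Let $D(t)$ be the flow of Theorem \ref{thm: GU}, with time rescaled so that the normal speed is
$$
\xi=\frac{n-k}k\,\frac{\sigma_{k-1}}{\sigma_k}.
$$
The speed is a decreasing function of $A$. It equals $r$ on the cylinder $\{|y|=r\}$ and is smaller than $r$ on the sphere $\{|X|=r\}$. Hence $\max|y|$ and $\max|X|$ grow at most by the factor $e^t$.

The next lemma is an instance of the reflection principle of Chow and Gulliver \cite{CG01}. We include the short proof.

\begin{lem}\label{lem: reflection}
Assume that $D(0)\subset\{|y|\leq R\}$. If $(y_1,z)\in D(t)$ and $|y_2|<|y_1|-2R$ then $(y_2,z)\in D(t)$.
\end{lem}
\begin{proof}
The hyperplane $\Pi$ which bisects $(y_1,z)$ and $(y_2,z)$ is parallel to the $z$-axis. Its distance from the axis is
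$$
\frac{|y_1|^2-|y_2|^2}{2|y_1-y_2|}\geq\frac{|y_1|-|y_2|}2>R .
$$
So the closed half-space $H$ bounded by $\Pi$ which contains $(y_1,z)$ is disjoint from $D(0)$. Let $D'(t)$ be the mirror image of $D(t)$ in $\Pi$. It suffices to prove that $D(t)\cap H\subset D'(t)$ for all $t$.

Fix $\delta>0$ and set $E(t)=D'((1+\delta)t+\delta)$. Suppose that $D(t)\cap H$ is not always contained in the interior of $E(t)$, and let $t_0>0$ be the first time when this fails. The flow is strictly expanding, so $D(t)\cap\Pi=D'(t)\cap\Pi$ always lies in the interior of $E(t)$. Therefore $D(t_0)$ touches $\partial E(t_0)$ from inside at a point of $H\setminus\Pi$. At this point the curvature of $D(t_0)$ is at least that of $E(t_0)$, so $\partial E$ moves strictly faster than $\partial D$. Then $D(t)\cap H\not\subset E(t)$ shortly before $t_0$, a contradiction. We conclude by letting $\delta\to0$.
\end{proof}

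\begin{thm}\label{thm: thin AF}
Let $(D_i)$ be a $k$-thin sequence for which $\mu_{j,i}\to\mu_j$, $0\leq j\leq k$. Then
$$
\varrho_0\leq\varrho_1\leq\cdots\leq\varrho_k\quad\text{almost everywhere on }(0,+\infty).
$$
\end{thm}
\begin{proof}
We argue by induction on $k$. By Lemma \ref{lem: thin bounds} we may assume that $\varrho_0\leq\cdots\leq\varrho_{k-1}$ holds for every $k$-thin sequence; for $k=1$ this is void. It remains to show that $\varrho_{k-1}\leq\varrho_k$. Fix $\tau>0$ and let $D_i(t)$, $0\leq t\leq\tau$, be the flow starting from $D_i$. The constants in $O(\cdot)$ may now depend on $\tau$.

\medbreak\noindent{\bf Step 1}: Evolution of the measures. Under a normal variation with speed $\xi$ one has $\partial_t(\sigma_jdS)=\big((j+1)\xi\sigma_{j+1}-\tr(T_{j-1}\nabla^2\xi)\big)dS$, see \cite{Re73}. We also have $\partial_t\chi(s)=L^{-1}\chi'\nu_z\xi$ and $\nabla^2\chi(s)=L^{-2}\chi''Z\otimes Z-L^{-1}\chi'\nu_zA$. Integrating by parts twice we obtain
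\begin{equation}\label{eq: evolution}
\frac d{dt}\int\chi\sigma_j=\int\xi\Big((j+1)\chi\sigma_{j+1}+\frac{j+1}L\chi'\nu_z\sigma_j-\frac1{L^2}\chi''T_{j-1}(Z,Z)\Big).
\end{equation}
For $\chi=1$ and $j=k$, Newton's inequality gives $\frac d{dt}\int\sigma_k\leq C\int\sigma_k$. Hence $(D_i(t))_i$ is $k$-thin, uniformly in $t\in[0,\tau]$, and Lemma \ref{lem: thin bounds} applies at each time.

For $1\leq j\leq k$ we have $j\int\xi\sigma_j=\frac d{dt}\int\sigma_{j-1}$, and $\int\xi$ is the derivative of the volume. Therefore
$$
\int_0^\tau\!\!\int\xi\,\sigma_j\,dS\,dt=O(L),\qquad0\leq j\leq k .
$$
For $j\leq k$ the last two terms of \eqref{eq: evolution} thus have norm $O(1)$ in $L^1(0,\tau)$.

Let $0\leq\chi\in\Cc_c^\infty((0,+\infty))$. For $j=k-1$ the main term in \eqref{eq: evolution} is $(n-k)\int\chi\sigma_{k-1}$. For $j=k$, Lemma \ref{lem: Newton} and \eqref{eq: E1} bound the main term:
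$$
\frac{(k+1)(n-k)}k\int\chi\,\frac{\sigma_{k+1}\sigma_{k-1}}{\sigma_k}\leq(n-1-k)\int\chi\sigma_k+O(1).
$$
Pass to a subsequence along which the measures associated with $D_i(\tau)$ converge, and denote the resulting objects by $\mu_j^\tau$ and $\varrho_j^\tau$. Integrating in time and dividing by $L$ we get $\mu_{k-1}^\tau=e^{(n-k)\tau}\mu_{k-1}$ and $\mu_k^\tau\leq e^{(n-1-k)\tau}\mu_k$ on $(0,+\infty)$. Hence, almost everywhere there,
\begin{equation}\label{eq: growth}
\varrho_{k-1}^\tau=e^\tau\varrho_{k-1},\qquad\varrho_k^\tau\leq e^\tau\varrho_k .
\end{equation}

\medbreak\noindent{\bf Step 2}: The slices at time $\tau$ are almost round. For $s>0$ let $b_i(s)$ be the maximum of $|y|$ on $D_i(\tau)^s$, with $b_i(s)=0$ if this slice is empty. Since $D_i(\tau)$ is star-shaped, $b_i(s)/s$ is non-increasing. By Helly's theorem we may assume that $b_i\to b$ pointwise, and $b(s)/s$ is non-increasing.

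If $\chi\geq0$ is supported in $(s_1,s_2)$, where $s_1>0$, then $\langle y,\nu\rangle\leq\frac{s_2}{s_1}b_i(s_1)$ on the support of $\chi(s)$. By \eqref{eq: E2} and \eqref{eq: ck} we get $\mu_{k-1}^\tau\leq\frac{s_2}{s_1}b(s_1)\mu_k^\tau$ on $(s_1,s_2)$. As $b$ is continuous off a countable set, it follows that
\begin{equation}\label{eq: outer}
(\varrho_{k-1}^\tau)^{n-k}\leq b\,(\varrho_k^\tau)^{n-1-k}\quad\text{almost everywhere.}
\end{equation}
On the other hand, by Lemma \ref{lem: reflection} the slice $D_i(\tau)^s$ contains the open ball of radius $(b_i(s)-2R)_+$. Here $R$ is the constant of the initial sequence and does not depend on $\tau$. By \eqref{eq: slices}, the isoperimetric inequality and the induction hypothesis,
\begin{equation}\label{eq: inner}
b-2R\leq\varrho_0^\tau\leq\varrho_{k-1}^\tau\quad\text{almost everywhere.}
\end{equation}

\medbreak\noindent{\bf Step 3}: Combining \eqref{eq: growth}, \eqref{eq: outer} and \eqref{eq: inner} we obtain
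$$
\varrho_{k-1}^{\,n-k}\leq(\varrho_{k-1}+2Re^{-\tau})\,\varrho_k^{\,n-1-k}
$$
almost everywhere on $(0,+\infty)$. Letting $\tau\to+\infty$ through the integers gives $\varrho_{k-1}\leq\varrho_k$.
\end{proof}

\section{The radius of the envelope}\label{sec: radius}
The next theorem replaces the Alexandrov--Fenchel inequalities for the sets $\Omega_t$. One may think of $\eta\sigma_k^+$ as the curvature measure of the $k$-convex envelope of $\Omega_t$, and of $\rho(t)$ as the radius $r_{k-1}$ of this envelope. Then \eqref{eq: rho} should be compared with Lemma \ref{lem: variation}, and it is the analogue of the formula for the derivative of the energy of an envelope in \cite{BB10,LN15}. No convexity is assumed.

\begin{thm}\label{thm: radius}
Let $u$ be a Morse defining function of $\Omega$. There is a measurable function $\eta:\Omega\to[0,1]$ such that the continuous non-decreasing function $\rho$ defined by
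\begin{equation}\label{eq: rho}
\rho(t)^{n-k}:=\frac{n-k}{c_k}\int_{\Omega_t}\eta\,\sigma_k^+(\kappa)\,dx,\qquad\min u\leq t\leq0,
\end{equation}
satisfies
\begin{align}
\rho(t)^{n-1-k}&\leq\frac1{c_k}\int_{\{u=t\}}\eta\,\sigma_k^+(\kappa)&&\text{for almost every }t,\label{eq: rho AF}\\
P^*(\Omega_t)&\leq c_0\,\rho(t)^{n-1}&&\text{for all }t<0,\label{eq: rho area}\\
|\Omega_t|&\leq|B_{\rho(t)}|&&\text{for all }t\leq0.\label{eq: rho volume}
\end{align}
\end{thm}
\begin{proof}
\noindent{\bf Step 1}: The obstacle. Extend $1-u$ to a smooth positive Morse function $\psi$ on $\R^n$ such that $\psi<1$ outside $\overline\Omega$ and $\psi(x)=(1+|x|^2)^{-1/2}$ for $|x|$ large. Define
$$
N(y,z)=\frac z{\psi(y/z)}\quad\text{for }z>0,\qquad N(y,z)=|(y,z)|\quad\text{for }z\leq0 .
$$
This function is positive, smooth and homogeneous of degree one on $\R^{n+1}\setminus\{0\}$. Hence $G=\{N\leq1\}$ is a star-shaped domain. The upper part of $\partial G$ is parametrized by $x\mapsto\psi(x)(x,1)$, and the rest is a hemisphere, so $z$ is a Morse function on $\partial G$. The part $\partial G\cap\{z>1\}$ corresponds to $x\in\Omega$, and the slice of $G$ at height $s>1$ is $s\cdot\{u\leq1-s\}$.

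For $L\geq1$ put $N_L(y,z)=N(y,z/L)$ and $G_L=\{N_L\leq1\}$. We identify $\partial G_L$ with $\partial G$ by the map $(y,z)\mapsto(y,z/L)$.

\medbreak\noindent{\bf Step 2}: We claim that for $p\in\{0,1\}$ the measures $L^{-1}\sigma_k^+\omega^pdS$ of $\partial G_L$ have densities which converge in $L^1(\partial G)$ as $L\to+\infty$, and that on $\partial G\cap\{z>1\}$ the limit is
\begin{equation}\label{eq: limit measure}
(1-u)^{n-1-k+2p}\,\sigma_k^+(\kappa)\,|\nabla u|^{1-p}\,dx .
\end{equation}
Indeed, $\omega\,dS$ is $n+1$ times the cone volume measure. Hence on $\partial G_L$ it equals $L\,d\mathsf v$, where $d\mathsf v$ is the measure $\omega\,dS$ of $\partial G$. On the upper part $d\mathsf v=\psi^{n+1}dx$. By Euler's identity $\omega=1/|\nabla N_L|$ on $\partial G_L$, so that
$$
L^{-1}\sigma_k^+\omega^p\,dS=\sigma_k^+\,|\nabla N_L|^{1-p}\,d\mathsf v .
$$
The second fundamental form of $\partial G_L$ is the restriction of $D^2N_L/|\nabla N_L|$ to the tangent space, and $D^2N_L$ is bounded on $\partial G_L$ uniformly in $L$. The density above is thus at most $C|\nabla_yN|^{1-p-k}$. This function is integrable on $\partial G$: indeed $|\nabla_yN|$ is comparable to the length of the gradient of the Morse function $z|_{\partial G}$, and $k<n$.

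At a point where $\nabla_yN\neq0$ we have $|\nabla N_L|\to|\nabla_yN|$, and the principal curvatures of $\partial G_L$ tend to those of the horizontal slice of $\partial G$ together with a zero. Convergence in $L^1$ follows by dominated convergence. At the point corresponding to $x\in\Omega$ the slice has curvatures $\kappa/\psi$, and $|\nabla_yN|=|\nabla u|/\psi^2$. This gives \eqref{eq: limit measure}.

\medbreak\noindent{\bf Step 3}: The envelope. Apply Theorem \ref{thm: envelope} to $G_L$ with $\vep=1$, for $L=1,2,\dots$. We get strictly $k$-convex domains $D_L\supset G_L$ and functions $\eta_L$ on $\partial G$. By \eqref{eq: envelope size}, by \eqref{eq: orthogonal} with $\chi=1$ and $p=0$, and by Step 2, the sequence $(D_L)$ is $k$-thin. Choose a subsequence along which the measures $\mu_j$ exist and $\eta_L$ converges weakly-$*$ in $L^\infty(\partial G)$ to a function $\eta$. We regard $\eta$ as a function on $\Omega$.

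Let $\chi\in\Cc_c^\infty((1,+\infty))$. Applying \eqref{eq: orthogonal} to $\chi(z/L)$ and using Step 2 we find
$$
\lim\frac1L\int_{\partial D_L}\chi(s)\,\sigma_k\,\omega^p\,dS=\int_\Omega\chi(1-u)\,(1-u)^{n-1-k+2p}\,\eta\,\sigma_k^+(\kappa)\,|\nabla u|^{1-p}\,dx .
$$
Set
$$
a_p(t):=\frac1{c_k}\int_{\{u=t\}}\eta\,\sigma_k^+(\kappa)\,|\nabla u|^{-p},
$$
so that $\rho(t)^{n-k}=(n-k)\int_{-\infty}^ta_1$ by the coarea formula. The case $p=0$ of the above limit says that
\begin{equation}\label{eq: mu k}
\varrho_k(s)^{n-1-k}=s^{n-1-k}a_0(1-s)\quad\text{for almost every }s>1 .
\end{equation}
The case $p=1$, combined with \eqref{eq: E3} and \eqref{eq: ck}, says that for $\zeta=s^{n+1-k}\chi$,
$$
(n-k)\int\zeta(s)\,a_1(1-s)\,ds=\int\zeta'(s)\,s^{k-n}\,d\mu_{k-1}(s).
$$
Thus on $(1,+\infty)$ the distribution $s^{k-n}\mu_{k-1}$ has derivative $-(n-k)a_1(1-s)$. It vanishes for large $s$, so it is the function $\rho(1-s)^{n-k}$, where $\rho$ is extended by zero to the left of $\min u$. In other words
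\begin{equation}\label{eq: mu k-1}
\varrho_{k-1}(s)=s\,\rho(1-s)\quad\text{for almost every }s>1 .
\end{equation}

\medbreak\noindent{\bf Step 4}: By Theorem \ref{thm: thin AF} we have $\varrho_{k-1}\leq\varrho_k$ almost everywhere. In view of \eqref{eq: mu k} and \eqref{eq: mu k-1} this is \eqref{eq: rho AF}. We also have $\varrho_0\leq\varrho_{k-1}$. Since $D_L^s\supset s\,\Omega_{1-s}$, \eqref{eq: slices} then gives \eqref{eq: rho area} for almost every $t<0$. It extends to all $t<0$ because $P^*(\Omega_t)$ is non-decreasing and $\rho$ is continuous. Finally \eqref{eq: rho volume} follows from \eqref{eq: rho area} and the isoperimetric inequality, by continuity when $t=0$.
\end{proof}

\section{Proofs of the main results}\label{sec: proofs}

\subsection{The Alexandrov--Fenchel inequalities}
\begin{proof}[Proof of Theorem \ref{theorem: AF}]
We start with (b). Choose a Morse defining function $u$ of a slightly larger domain such that $\Omega=\{u<t_0\}$ for a regular value $t_0<0$. By Theorem \ref{thm: radius}, for almost every $t\in(t_0,0)$,
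$$
\left(\frac{P^*(\Omega)}{c_0}\right)^{\frac{n-1-k}{n-1}}\leq\rho(t)^{n-1-k}\leq\frac1{c_k}\int_{\{u=t\}}\sigma_k^+(\kappa).
$$
The right-hand side is continuous at $t_0$, and (b) follows.

We turn to (a). A globally $k$-convex domain is globally $j$-convex for $1\leq j\leq k$, and $r_{-1}\leq r_0$ is the isoperimetric inequality. So it suffices to prove that $r_{k-1}(\Omega)\leq r_k(\Omega)$.

Let $v$ be an entire $(k+1)$-convex function defining $\Omega$, and assume that $\overline\Omega\subset B_R$. On $\overline B_{2R}$ consider
$$
\tilde v=M\big(v,\Lambda(|x|^2-R^2)\big)+\ell,
$$
where $\Lambda$ is large and $\ell$ is a small linear function chosen, by Sard's theorem, so that $\tilde v$ is a Morse function. Then $\tilde v$ is $(k+1)$-convex. Moreover $\tilde v-\ell$ equals $v$ near $\overline\Omega$, is positive outside $\overline\Omega$, and equals $\Lambda(|x|^2-R^2)$ for $|x|\geq3R/2$. For $\Lambda$ large and $\ell$ small, $U=\{\tilde v<2\Lambda R^2\}$ is a round ball and $u=\tilde v-2\Lambda R^2$ is a Morse defining function of $U$.

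Apply Theorem \ref{thm: radius} to $u$, and write $U_t=\{u<t\}$. Here $\sigma_k^+(\kappa)=\sigma_k(\kappa)\geq0$. By Lemma \ref{lem: variation}, at regular values,
$$
V_{k-1}(U_t)-\rho(t)^{n-k}=\frac{n-k}{c_k}\int_{U_t}(1-\eta)\,\sigma_k(\kappa)\,dx .
$$
The right-hand side is non-negative and non-decreasing in $t$. At $t=0$ the left-hand side is non-positive by \eqref{eq: rho volume}, because $U$ is a ball. So both sides vanish identically and $\rho(t)=r_{k-1}(U_t)$. Now \eqref{eq: rho AF} gives $r_{k-1}(U_t)\leq r_k(U_t)$ for almost every $t$. As $\ell\to0$ and $t\to-2\Lambda R^2$ the domains $U_t$ converge smoothly to $\Omega$, which completes the proof.
\end{proof}

\subsection{Symmetrization}
Once Theorem \ref{thm: radius} is available we can follow the scheme of \cite{Ts89,Tr97}, with the measure $\eta\sigma_k$ in place of $\sigma_k$.

\begin{proof}[Proof of Theorem \ref{theorem: symmetrization}]
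Put $k=m-1$ and $R=r_{m-2}(\Omega)$. Radial functions are regarded as functions of $r\in[0,+\infty)$. The function $w$ is determined by
\begin{equation}\label{eq: w}
\frac{c_k}m\,r^{n-m}w'(r)^m=\int_{B_r}f^\star\,dx,\qquad w(R)=0 .
\end{equation}

\medbreak\noindent{\bf Step 1}: Assume that $u$ is a Morse defining function. Let $\eta$ and $\rho$ be given by Theorem \ref{thm: radius}. Since $\kappa\in\overline\Gamma_k$ and $\eta\leq1$, Lemma \ref{lem: variation} shows that $\rho(0)\leq R$. By \eqref{eq: rho volume}, $\rho$ is positive on $(\min u,0]$, and hence it is locally absolutely continuous there.

Let $\mathfrak m_t$ be the measure with density $c_k^{-1}\eta\sigma_k(\kappa)$ on $\{u=t\}$. By \eqref{eq: rho AF} and \eqref{eq: rho}, for almost every $t$,
\begin{equation}\label{eq: two}
\int d\mathfrak m_t\geq\rho^{n-m},\qquad\int\frac{d\mathfrak m_t}{|\nabla u|}=\rho^{n-m}\rho' .
\end{equation}
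In particular $\rho'\geq1/\max|\nabla u|$. So $\rho$ has an inverse $g:[0,\rho(0)]\to[\min u,0]$, which is Lipschitz with constant $\max|\nabla u|$. We extend $g$ by zero and set $u^\sharp(x)=g(|x|)$. Then $\{u^\sharp<t\}=B_{\rho(t)}$, and (i) is \eqref{eq: rho volume}.

By the divergence theorem, \eqref{eq: level}, H\"older's inequality and \eqref{eq: two}, for almost every $t$,
\begin{align}
\int_{\Omega_t}f\,dx&=\frac1m\int_{\{u=t\}}\sigma_k(\kappa)|\nabla u|^m\geq\frac{c_k}m\int|\nabla u|^m\,d\mathfrak m_t\notag\\
&\geq\frac{c_k}m\,\frac{\big(\int d\mathfrak m_t\big)^{m+1}}{\big(\int|\nabla u|^{-1}d\mathfrak m_t\big)^m}\geq\frac{c_k}m\,\frac{\rho^{n-m}}{(\rho')^m}.\label{eq: main}
\end{align}
The integral of the left-hand side over $t\in(\min u,0)$ is $I_m[u]$. The integral of the right-hand side is $I_m[u^\sharp]$, by the change of variable $r=\rho(t)$. This proves (ii).

By \eqref{eq: rho volume} and the Hardy--Littlewood inequality, $\int_{\Omega_t}f\leq\int_{B_{\rho(t)}}f^\star$. Since $\rho$ maps null sets to null sets, \eqref{eq: main} gives
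\begin{equation}\label{eq: g}
\frac{c_k}m\,r^{n-m}g'(r)^m\leq\int_{B_r}f^\star\,dx\quad\text{for almost every }r>0 .
\end{equation}
Comparing with \eqref{eq: w} we get $g'\leq w'$ on $(0,R)$. As $g(R)=w(R)=0$, (iii) follows.

\medbreak\noindent{\bf Step 2}: The general case. By Hopf's lemma $\nabla u\neq0$ on $\partial\Omega$. Approximate $u$ in $\Cc^2(\overline\Omega)$ by smooth functions, and add small multiples of $|x|^2$, small generic linear functions and small constants. We obtain smooth $m$-convex Morse functions $u_i>u$ which converge to $u$ in $\Cc^2(\overline\Omega)$. For large $i$, $u_i$ is a Morse defining function of $\Omega^i=\{u_i<0\}\Subset\Omega$, and $\partial\Omega^i\to\partial\Omega$ in $\Cc^2$. Hence $r_{m-2}(\Omega^i)\to R$ and $I_m[u_i]\to I_m[u]$. Moreover $f_i={\bf 1}_{\Omega^i}\sigma_m(D^2u_i)$ tends to ${\bf 1}_\Omega f$ in $L^1$, so that $f_i^\star\to f^\star$ in $L^1$.

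The functions $g_i$ given by Step 1 are uniformly Lipschitz. A subsequence converges uniformly to a non-decreasing Lipschitz function $g$, with $g(0)=\min u$ and $g=0$ on $[R,+\infty)$, and $g_i'\to g'$ weakly-$*$. Property (i) passes to the limit by uniform convergence, (ii) by weak lower semicontinuity, and \eqref{eq: g} by weak convergence. As before \eqref{eq: g} implies (iii).

\medbreak\noindent{\bf Step 3}: Assume that $\Omega$ is globally $k$-convex. By Lemma \ref{lem: global} the regular sublevel sets $\{u_i<t\}$, $t\leq0$, are globally $k$-convex. By Lemma \ref{lem: variation} and Theorem \ref{theorem: AF}(a), the properties \eqref{eq: rho AF} and \eqref{eq: rho volume} hold for $u_i$ with $\eta=1$. With this choice $\rho(t)=r_{m-2}(\{u_i<t\})$ at regular values. Steps 1 and 2 use nothing else from Theorem \ref{thm: radius}, so we may run them with $\eta=1$.

If $t\in(\min u,0)$ is a regular value of $u$, it is a regular value of $u_i$ for large $i$, and the corresponding level sets converge in $\Cc^2$. Passing to the limit in $g_i\big(r_{m-2}(\{u_i<t\})\big)=t$ we obtain the last assertion.
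\end{proof}

\subsection{The Faber--Krahn inequality}
\begin{proof}[Proof of Theorem \ref{theorem: FK}]
Let $B=B_R$. By \cite{Wa94} the eigenvalue $\lambda_m(B)$ has a negative $m$-convex eigenfunction $-\phi$, smooth in $B$ and unique up to a positive factor. Hence $\phi$ is radial and non-increasing, and
$$
\frac{c_{m-1}}m\big(r^{n-m}|\phi'|^m\big)'=\lambda_m(B)\,|\Sp^{n-1}|\,r^{n-1}\phi^m .
$$
Let $h\geq0$ be a Lipschitz function on $[0,R]$ which vanishes near $R$. By Young's inequality,
$$
-|\phi'|^m\Big(\frac{h^{m+1}}{\phi^m}\Big)'=-(m+1)h'\Big(\frac{h|\phi'|}\phi\Big)^m-m\Big(\frac{h|\phi'|}\phi\Big)^{m+1}\leq|h'|^{m+1}.
$$
Multiplying by $\frac{c_{m-1}}mr^{n-m}$ and integrating by parts we get $\lambda_m(B)\int_Bh^{m+1}dx\leq I_m[h]$.

Now let $u\in\Phi_m(\Omega)$. Take $h=(|u^\sharp|-\vep)_+$ and let $\vep\to0$. By parts (i) and (ii) of Theorem \ref{theorem: symmetrization},
$$
\lambda_m(B)\int_\Omega|u|^{m+1}dx\leq\lambda_m(B)\int_B|u^\sharp|^{m+1}dx\leq I_m[u^\sharp]\leq I_m[u].
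$$
Taking the infimum over $u$ proves the theorem.
\end{proof}

\subsection*{Concluding remarks}
The orthogonal relation is what allows us to do without \eqref{eq: AF} on a general domain. The same weight $\eta$ appears in the derivative \eqref{eq: rho} of the radius and in the lower bound \eqref{eq: rho AF}. The part of a level set which does not touch its envelope can therefore be dropped in \eqref{eq: main}.

Two questions are left open here. The first is \eqref{eq: AF} for a $k$-convex domain which is not globally $k$-convex. In that case $\rho(t)$ may be smaller than $r_{k-1}(\Omega_t)$, and for this reason we do not identify $u^\sharp$ with Tso's symmetrand on such domains. The second is whether balls are the only domains for which equality holds in Theorems \ref{theorem: FK} and \ref{theorem: AF}.

\end{document}
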